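\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Chern roots and Hartshorne's Conjecture for abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Hartshorne's Conjecture predicts that smooth subvarieties of small codimension in projective space are complete intersections~\cite{Har74}. We prove the analogous statement for a very general principally polarized abelian variety, in every codimension, when the dimension is large compared to the canonical class of the subvariety.

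We work over $\bC$. Let $(A,\theta)$ be a principally polarized abelian variety of dimension $g$. We say that $A$ is {\bf $c$-generic} if, for $i\leq c$, every Hodge class in $H^{2i}(A,\bQ)$ is a multiple of $\theta^i$. A very general $(A,\theta)$ is $c$-generic for all $c$, and so is the Jacobian of a very general curve~\cite[\S\S17.4--17.5]{BL04}. Let $X$ be a smooth subvariety of codimension $c\leq g/4$ in a $c$-generic $A$. The total Chern class of its normal bundle then has the form $\prod_{i=1}^c(1+a_i\theta)$ for some complex numbers $a_i$, the {\bf Chern roots} of $X$, and $K_X\equiv k\theta$ where $k=\sum a_i$ is a positive integer (Lemma~\ref{lem:lefschetz}). We call $X$ an {\bf iterated complete intersection} if there is a chain of normal varieties
\[
A=Y_0\supset Y_1\supset\dots\supset Y_c=X
\]
in which $Y_i$ is the zero scheme of a section of $L_i|_{Y_{i-1}}$, for an ample line bundle $L_i$ on $A$.

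\begin{theorem}\label{thm:main}
Let $A$ be $c$-generic of dimension $g\geq 30^c$, and let $X\subset A$ be a smooth subvariety of codimension $c$ with $K_X\equiv k\theta$. Assume one of the following:
\begin{enumerate}
\item[(a)] $g\geq 30^c\,k(1+\log k)$;
\item[(b)] the Chern roots of $X$ are real, any two differ by at least $\varepsilon k$, and $\varepsilon g\geq 8^c(1+\log k)$.
\end{enumerate}
Then the Chern roots are integers $1\leq a_1\leq\dots\leq a_c$, and $X$ is an iterated complete intersection with $L_i\equiv a_i\theta$. If no $a_i$ is the sum of a subcollection of $a_1,\dots,a_{i-1}$, then $X$ is the complete intersection of $c$ divisors of $A$.
\end{theorem}

For fixed $c$, part (a) allows $k$ to grow like $g/\log g$, and part (b) allows it to grow exponentially in $g$. If $X$ is cut out, as a scheme, by any number of divisors of class at most $d\theta$, then its conormal bundle twisted by $d\theta$ is nef, so $k\leq cd$. Thus (a) applies to all such $X$ once $g\gg c,d$. The word ``iterated'' cannot be removed, even for $c=k=2$ (Remark~\ref{rmk:theta}). We do not obtain a bound on $g$ that depends on $c$ alone; the corresponding statement is also open for projective space.

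For subvarieties of projective space whose dimension is large compared to their degree, the conjecture goes back to Hartshorne~\cite[Theorem~3.3]{Har74} and to Barth and Van de Ven~\cite{BV74,Bar75}. The bounds were improved by Ran~\cite{Ran83} and Holme--Schneider~\cite{HS85} in codimension two, and by Bertram--Ein--Lazarsfeld~\cite{BEL91} in general. The recent preprint~\cite{Pre26} treats all varieties whose degree is less than their dimension. On abelian varieties, the topological side of the story is well developed: Sommese~\cite{Som82} proved a Barth--Lefschetz theorem, and Debarre~\cite{Deb95a,Deb95b} proved connectedness theorems. Benoist and Debarre~\cite{BD23} combined Sommese's theorem with the genericity of $A$, as we do in Lemma~\ref{lem:lefschetz}, to get divisibility conditions on the class of $X$. We are not aware of an earlier result that produces the equations of $X$ from numerical hypotheses like ours.

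The arguments for projective space draw on its lines or on the negativity of its canonical bundle, and an abelian variety offers neither. In their place we use Theorem~\ref{thm:split}, a filtration theorem for nef bundles which holds on any variety of Picard number one. The idea is to compare the Chern roots of a bundle with its Harder--Narasimhan slopes. Each quotient sheaf gives a long sequence of intersection numbers, which satisfies a linear recurrence determined by the Chern roots, and whose growth is limited by the Hodge index inequalities. This shows that the slopes can barely be more spread out than the roots. Bogomolov's inequality points in the opposite direction, and integrality forces it to be an equality.

Two other steps have precedents. Positivity of Segre classes is used to constrain Chern roots in codimension two in~\cite{HS85}; Lemma~\ref{lem:sector} is a version for higher rank. The passage from the normal bundle to equations, through the formal neighborhood of $X$, follows an idea of Faltings~\cite{Fal81}.

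\section{Setup and Background}
Varieties are irreducible and reduced. We start with what is known about the topology of $X\subset A$. In a symplectic basis we have $\theta=\sum e_j\wedge f_j$, so $\theta^i/i!$ is an indivisible element of $H^{2i}(A,\bZ)$ for $i\leq g$. If $A$ is $1$-generic, then its N\'eron--Severi group is $\bZ\theta$, and so $A$ is simple.

\begin{lemma}\label{lem:lefschetz}
Let $A$ be $c$-generic and let $X\subset A$ be smooth of codimension $c$, with $1\leq c\leq g/4$ and normal bundle $N$. Then:
\begin{enumerate}
\item $N$ is ample, $\pi_1(X)\cong\pi_1(A)$, and $H^j(A,\bZ)\cong H^j(X,\bZ)$ for $j\leq 2c$;
\item $\Pic A\cong\Pic X$, and $c_i(N)$ is an integer multiple of $\theta^i/i!$ for $i\leq c$;
\item $X$ meets every closed subvariety of $A$ of dimension at least $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $A$ is simple, $N$ is ample by~\cite[Proposition~4.1]{Har71}. Sommese's theorem~\cite[\S3]{Som82} then says that $\pi_j(A,X)=0$ for $j\leq g-2c+1$, which gives (1). The isomorphisms in (1) respect Hodge structures. This gives the claim on Chern classes, and also, by the exponential sequence, the claim on Picard groups. Finally, the class of $X$ is a positive multiple of $\theta^c$, so $X\cdot W\cdot\theta^{\dim W-c}>0$ whenever $\dim W\geq c$.
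\end{proof}

We need the following case of Debarre's connectedness theorem~\cite{Deb95a}.

\begin{theorem}\label{thm:connected}
Let $V\to A$ and $W\to A$ be finite morphisms from normal varieties to a simple abelian variety, with $\dim V+\dim W>\dim A$. Then both morphisms factor through an isogeny $A'\to A$ in such a way that $V\times_{A'}W$ is connected.
\end{theorem}

\begin{lemma}\label{lem:formal}
In the situation of Lemma~\ref{lem:lefschetz}, let $Y\subseteq A$ be a normal closed subvariety with $X\subsetneq Y$. Assume that $Y$ is smooth along $X$ and that $N_{X/Y}$ is ample. Let $\widehat Y$ be the completion of $Y$ along $X$. For any line bundle $L$ on $Y$, every section of $L$ over $\widehat Y$ extends to $Y$.
\end{lemma}

\begin{proof}
The formal-rational functions on a normal variety along a connected closed subset form a field, denoted $K(\widehat Y)$ in our case. We first show that $K(\widehat Y)=K(Y)$, by an argument of B\u{a}descu and Schneider~\cite[Chapter~9]{Bad04}. Since the normal bundle is ample, $K(\widehat Y)$ is finite over $K(Y)$; this is~\cite[Theorem~6.7]{Har68}, applied to a resolution of $Y$ that is an isomorphism near $X$. Let $f\colon Y'\to Y$ be the normalization of $Y$ in $K(\widehat Y)$, and apply Theorem~\ref{thm:connected} to $Y'$ and $X$. The isogeny is an isomorphism because $\pi_1(X)\to\pi_1(A)$ is onto. Hence $f^{-1}(X)$ is connected, and the formal-rational functions on $Y'$ along $f^{-1}(X)$ form a field. By~\cite[Theorem~2.7]{HM68} this field is $K(Y')\otimes_{K(Y)}K(\widehat Y)$. As $K(Y')=K(\widehat Y)$, the extension must be trivial.

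A section of $L$ over $\widehat Y$ therefore comes from a rational section on $Y$. By faithful flatness of completion, this rational section is regular at every point of $X$. Every prime divisor of $Y$ meets $X$ by Lemma~\ref{lem:lefschetz}(3), so the section has no poles, and it is regular because $Y$ is normal.
\end{proof}

For the rest of this section, $X$ is any smooth projective variety of dimension $n\geq 2$, with an ample class $h$. For $z\in H^{2j}(X,\bQ)$ we write $\langle z\rangle=(z\cdot h^{n-j})/h^n$. If $G$ is a torsion-free sheaf of rank $\rho$, then its {\bf degree} is $\langle c_1(G)\rangle$, its {\bf slope} is $\langle c_1(G)\rangle/\rho$, and its {\bf discriminant} is
\[
\Delta(G)=\langle c_1(G)^2-2\rho\,\ch_2(G)\rangle.
\]
Stability always refers to this slope. We use Bogomolov's inequality in the following form.

\begin{theorem}\label{thm:bogomolov}
If $G$ is torsion-free and stable, then $\Delta(G)\geq 0$. If equality holds, then $G^{**}$ is a projectively flat vector bundle and $G^{**}/G$ is supported in codimension at least $3$.
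\end{theorem}

For reflexive $G$ this is~\cite[Corollary~3]{BS94}. The general case follows, since $\Delta(G)-\Delta(G^{**})=2\rho\langle Z\rangle$, where $Z$ is the effective cycle of codimension two defined by $G^{**}/G$.

In the next two lemmas, $E$ is a nef vector bundle of rank $r\geq 2$ on $X$, we assume that $n\geq 25^r$, and we assume that $c_i(E)=\gamma_ih^i$ in $H^{2i}(X,\bQ)$ for all $i$, with $k=\gamma_1\geq 1$. We define the {\bf Chern roots} of $E$ by $\sum\gamma_it^i=\prod_{i=1}^r(1+a_it)$. We put $\alpha_i=\re a_i$, and number the roots so that $\alpha_1\leq\dots\leq\alpha_r$. Thus $\sum\alpha_i=k$.

\begin{lemma}\label{lem:sector}
We have $\alpha_i\geq 0$ and $|\im a_i|\leq (4r^2/n)\,\alpha_i$ for all $i$.
\end{lemma}

\begin{proof}
Let $m=\lfloor n/r\rfloor$. By the Jacobi--Trudi formula, a nonzero minor of order at most $m$ of the infinite matrix $(\gamma_{j-i})$ is a skew Schur polynomial in the $\gamma_i$. It is thus a nonnegative combination of Schur polynomials, and its weight is at most $mr\leq n$. The Schur classes of a nef bundle have nonnegative degree~\cite{FL83}, \cite[Theorem~2.5]{DPS94}, so all these minors are nonnegative. Schoenberg proved that a polynomial of degree $r'\geq 1$ whose coefficients have this property has no zero in the sector $|\arg t|<\pi m/(m+r'-1)$~\cite[Theorem~1]{Sch55}. Our polynomial has degree at most $r$, and its zeros are the numbers $-1/a_i$ with $a_i\neq 0$. Each nonzero $a_i$ therefore satisfies
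\[
|\arg a_i|\leq\frac{\pi(r-1)}{m+r-1}\leq\frac{\pi r^2}{n}<\frac1{10},
\]
and the lemma follows on taking tangents.
\end{proof}

If $E$ were a direct sum of line bundles of degrees $\alpha_i$, every quotient of rank $s$ would have degree at least $\alpha_1+\dots+\alpha_s$. The next lemma says that this is nearly true for any $E$.

\begin{lemma}\label{lem:quotient}
Let $Q$ be a torsion-free quotient of $E$ of rank $s$ and degree $d$, where $0<s<r$. Put $b=\alpha_1+\dots+\alpha_s$ and $b'=b+\alpha_{s+1}-\alpha_s$. If $d<b$ and $n(b'-d)\geq 6^rk(1+\log k)$, then
\[
(b-d)(b'-d)\leq 16^{-r}.
\]
\end{lemma}

\begin{proof}
The quotient $Q$ defines a section of a Grassmann bundle of $E$ away from codimension two. Resolving it, we get a birational morphism $\pi\colon\widetilde X\to X$, with $\widetilde X$ smooth and projective, and a locally free quotient $\widetilde Q$ of $\pi^*E$. The class $\xi=c_1(\widetilde Q)$ is nef, and $\pi_*\xi=c_1(Q)$. For $0\leq j\leq n$, set
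\[
u_j=(\xi^j\cdot\pi^*h^{n-j})/h^n.
\]
Then $u_0=1$ and $u_1=d$. The Hodge index inequalities for nef classes~\cite[\S1.6.A]{Laz04} give
\begin{equation}\label{eq:hodge}
0\leq u_j\leq d^{\,j}\qquad(1\leq j\leq n).
\end{equation}

Let $z_0,\dots,z_t$ be the sums $\sum_{i\in I}a_i$ over the subsets $I\subset\{1,\dots,r\}$ of size $s$, with $z_0=a_1+\dots+a_s$. Note that $t<2^{r-1}$. We have $\re z_0=b$, and $|z_j|\geq\re z_j\geq b'>0$ for $j\geq 1$. By Lemma~\ref{lem:sector}, we also have $b\leq b'\leq k$ and $|z_0|\leq 2k$.

The bundle $\det\widetilde Q\otimes\pi^*\bigwedge^sE^*$ has a nowhere vanishing section, so its top Chern class $\prod_{j=0}^t(\xi-z_j\pi^*h)$ is zero. Let $\lambda$ be the linear functional on polynomials of degree at most $n$ given by $\lambda(x^j)=u_j$. Then $\lambda$ vanishes on every multiple of $\prod_{j=0}^t(x-z_j)$ in its domain. With $\ell=\lceil n/2^r\rceil$, one such multiple is
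\[
(x-z_0)\prod_{j=1}^t\bigl(1-(x/z_j)^{\ell}\bigr),
\]
since its degree is $1+t\ell\leq n/2+2^{r-1}\leq n$. Expand the product over $j$ and apply $\lambda$. The constant term of the product contributes $d-z_0$. By~\eqref{eq:hodge} we have $|\lambda((x-z_0)x^p)|\leq 3k\,d^{\,p}$ for $1\leq p<n$, so a term involving $i\geq 1$ of the factors $(x/z_j)^\ell$ contributes at most $3kq^i$ in absolute value, where $q=(d/b')^{\ell}$. Hence
\[
b-d\leq|d-z_0|\leq 3k\bigl((1+q)^t-1\bigr).
\]
Our hypothesis gives
\[
q\leq\exp\bigl(-\ell(b'-d)/k\bigr)\leq\exp\bigl(-3^r(1+\log k)\bigr)\leq(3\cdot 32^rk^2)^{-1},
\]
where the last step uses $r\geq 2$. In particular $tq\leq 1$, so $(1+q)^t-1\leq 2tq\leq 2^rq$. Since $b'-d\leq k$, we obtain $(b-d)(b'-d)\leq 3\cdot 2^rk^2q\leq 16^{-r}$.
\end{proof}

\section{Proof of the main result}

\begin{theorem}\label{thm:split}
Let $X$ be a smooth projective variety of dimension $n\geq 25^r$, where $r\geq 2$. Suppose that every divisor on $X$ is numerically equivalent to an integer multiple of the ample class $h$. Let $E$ be a nef bundle of rank $r$ with $c_i(E)=\gamma_ih^i$ in rational cohomology for all $i$, where $k=\gamma_1\geq 1$ and $2\gamma_2\in\bZ$. Assume one of the following:
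\begin{enumerate}
\item[(a)] $n\geq 25^r\,k(1+\log k)$;
\item[(b)] the Chern roots of $E$ are real, any two differ by at least $\varepsilon k$, and $\varepsilon n\geq 6^r(1+\log k)$.
\end{enumerate}
Then there are subbundles $0=E_0\subset E_1\subset\dots\subset E_m=E$ such that the quotients $E_j/E_{j-1}$ are stable and projectively flat, with non-increasing slopes.
\end{theorem}

\begin{proof}
Refine the Harder--Narasimhan filtration of $E$ to a filtration by subsheaves $E_j$ whose quotients $G_j=E_j/E_{j-1}$ are torsion-free and stable, with non-increasing slopes. Let $G_j$ have rank $r_j$ and degree $k_j\in\bZ$. Let $\mu_1\leq\dots\leq\mu_r$ be the list in which each slope $k_j/r_j$ is repeated $r_j$ times, and put
\[
\delta=\sum_{i=1}^r\mu_i^2-\sum_{i=1}^ra_i^2.
\]
Since $c_1(G_j)\equiv k_jh$ and $\ch_2$ is additive, we have
\begin{equation}\label{eq:delta}
\delta=\sum_j\frac{k_j^2}{r_j}-(k^2-2\gamma_2)=\sum_j\frac{\Delta(G_j)}{r_j}.
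\end{equation}
By Theorem~\ref{thm:bogomolov}, $\delta$ is nonnegative. It is also a rational number with denominator at most $\prod r_j\leq 2^r$. We will show that $\delta<2^{-r}$, so that $\delta=0$.

Put $\eta=4^{-r}$, $e_i=\alpha_i-\mu_i$, $\|e\|^2=\sum e_i^2$, and $D_s=e_1+\dots+e_s$. Since $D_r=0$, summation by parts gives
\begin{equation}\label{eq:parts}
\sum_i\mu_i^2-\sum_i\alpha_i^2=-2\sum_i\mu_ie_i-\|e\|^2=2\sum_{s=1}^{r-1}D_s(\mu_{s+1}-\mu_s)-\|e\|^2.
\end{equation}
Consider an index $s$ whose term in the last sum is positive, so that $D_s>0$ and $\mu_s<\mu_{s+1}$. Then one of the torsion-free sheaves $E/E_j$ has rank $s$ and degree $d=\mu_1+\dots+\mu_s$. In the notation of Lemma~\ref{lem:quotient}, we have $b-d=D_s$ and $b'-d=D_s+\alpha_{s+1}-\alpha_s$. We claim that
\[
D_s\,(D_s+\alpha_{s+1}-\alpha_s)\leq\eta^2.
\]
In case (a), this is clear if $b'-d\leq\eta$, and otherwise Lemma~\ref{lem:quotient} applies. In case (b), the lemma applies because $b'-d\geq\varepsilon k$.

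The claim implies that $D_s\leq\eta$ and $D_s(\alpha_{s+1}-\alpha_s)\leq\eta^2$. As $\mu_{s+1}-\mu_s\leq\alpha_{s+1}-\alpha_s+2\|e\|$, equation~\eqref{eq:parts} yields
\[
\sum_i\mu_i^2-\sum_i\alpha_i^2\leq 2r\eta^2+4r\eta\|e\|-\|e\|^2\leq 2r\eta^2+4r^2\eta^2\leq 5r^2\eta^2.
\]
Next, $\sum a_i^2$ is real, so $\sum\alpha_i^2-\sum a_i^2=\sum(\im a_i)^2$. This vanishes in case (b). In case (a), Lemma~\ref{lem:sector} bounds it by $16r^4k^2/n^2\leq r^2\eta^2$. In both cases $\delta\leq 6r^2\,16^{-r}<2^{-r}$, and so $\delta=0$.

By~\eqref{eq:delta}, every $\Delta(G_j)$ vanishes. Theorem~\ref{thm:bogomolov} shows that each $G_j^{**}$ is a projectively flat bundle, and that all the $G_j$, hence all the $E/E_j$, are locally free outside a closed set of codimension at least $3$. It remains to see that $G_j=G_j^{**}$. Suppose inductively that $E_{j-1}$ is locally free. Then $E/E_{j-1}$ has projective dimension at most one and is locally free in codimension two, so it satisfies Serre's condition $S_2$ and is reflexive. The sheaf $G_j$ is the kernel of a map from this reflexive sheaf to the torsion-free sheaf $E/E_j$, so it is reflexive as well. Thus $G_j$ and $E_j$ are locally free, which completes the induction.
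\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $c=1$ is clear, so assume $c\geq 2$. Let $N$ be the normal bundle of $X$, and note that $n=g-c\geq\frac56g$. By Lemma~\ref{lem:lefschetz}, the hypotheses of Theorem~\ref{thm:split} hold with $E=N$, $r=c$ and $h=\theta|_X$.

We first check that the resulting quotients of $N$ have rank one. Let $G$ be one of them, of rank $\rho$ and slope $\mu$. Since $G$ is projectively flat, its total Chern class is $(1+\mu\theta)^\rho$ in rational cohomology. Thus $\mu^\rho\theta^\rho$ lies in $H^{2\rho}(X,\bZ)=H^{2\rho}(A,\bZ)$, which means that $\rho!\,\mu^\rho\in\bZ$. No prime divides $\rho!$ to the power $\rho$, so $\mu\in\bZ$. If $\Theta$ is a theta divisor, then $G(-\mu\Theta)$ is a stable bundle with vanishing Chern classes, and so it comes from an irreducible unitary representation of $\pi_1(X)$~\cite{UY86}. This group is abelian, so $\rho=1$.

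Dualizing, and using $\Pic A\cong\Pic X$, we get subbundles $0=F_0\subset F_1\subset\dots\subset F_c=N^*$ with $F_i/F_{i-1}\cong L_i^{-1}|_X$, for line bundles $L_i$ on $A$ of non-decreasing degree. These degrees are the Chern roots, so $L_i\equiv a_i\theta$ with integers $a_1\leq\dots\leq a_c$. Moreover $a_1\geq 1$, since $L_1|_X$ is a quotient of the ample bundle $N$.

We now construct the $Y_i$ by induction, starting from $Y_0=A$. We require that $Y_i$ be a normal variety and a local complete intersection, that it contain $X$ in its smooth locus, and that the conormal bundle of $X$ in $Y_i$ be $N^*/F_i$. Suppose that $Y=Y_{i-1}$ has been constructed, and let $J\subset\cO_Y$ be the ideal of $X$. Then $J/J^2=N^*/F_{i-1}$ is filtered by the bundles $L_j^{-1}|_X$ with $j\geq i$. In particular, $N_{X/Y}$ is ample. The subbundle $F_i/F_{i-1}$ defines a nowhere vanishing section $\sigma$ of $(J/J^2)\otimes L_i$. For $p\geq 2$, the bundle
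\[
(J^p/J^{p+1})\otimes L_i=\operatorname{Sym}^p(J/J^2)\otimes L_i
\]
is filtered by line bundles of degree at most $a_i-pa_i<0$, so its $H^1$ vanishes by Kodaira vanishing. We can therefore lift $\sigma$ successively to sections of $(J/J^p)\otimes L_i$ for all $p$. By Lemma~\ref{lem:formal}, the resulting formal section extends to a section $s_i\in H^0(Y,L_i)$. Let $Y_i$ be its zero scheme.

The scheme $Y_i$ is an ample Cartier divisor in $Y$, so it is a connected local complete intersection. It contains $X$. Since $\sigma$ is nowhere vanishing, $Y_i$ is smooth along $X$, and the conormal bundle of $X$ in $Y_i$ is $N^*/F_i$. The singular locus of $Y_i$ misses $X$, so it has dimension less than $c$ by Lemma~\ref{lem:lefschetz}(3). As $\dim Y_i\geq n\geq c+1$, Serre's criterion shows that $Y_i$ is normal, and hence it is a variety. This completes the induction. The variety $Y_c$ contains $X$ and has the same dimension, so $Y_c=X$.

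Finally, suppose that no $a_i$ is the sum of a subcollection of $a_1,\dots,a_{i-1}$. Assume inductively that $s_1,\dots,s_{i-1}$ extend to $A$. By the Koszul resolution of $\cO_{Y_{i-1}}$, the section $s_i$ also extends to $A$, provided that
\[
H^{|I|}\Bigl(A,\;L_i\otimes\bigotimes_{j\in I}L_j^{-1}\Bigr)=0\qquad\text{for all nonempty }I\subseteq\{1,\dots,i-1\}.
\]
Each of these line bundles is ample or anti-ample, so it has cohomology only in degree $0$ or $g$. Since $0<|I|<g$, all the $s_i$ extend, and $X$ is a complete intersection in $A$.
\end{proof}

\begin{remark}\label{rmk:theta}
Iterated complete intersections need not be complete intersections. Let $A$ be very general with $g\geq 8$, so that its theta divisor $\Theta$ is smooth. The partial derivatives of the theta function are sections of $\cO_\Theta(\Theta)$ with no common zero. A general linear combination of them cuts out a smooth subvariety $X\subset A$ of class $\theta^2$, whose normal bundle $N$ is an extension of $\cO_X(\Theta)$ by itself. Suppose that $X$ is the complete intersection of divisors $D_1$ and $D_2$ of $A$. Then both have class $\theta$, and $N=\cO_X(D_1)\oplus\cO_X(D_2)$. Each summand admits a nonzero map to $\cO_X(\Theta)$, which must be an isomorphism because the degrees agree. Since $\Pic A\cong\Pic X$ and $h^0(A,\cO_A(\Theta))=1$, we get $D_1=D_2=\Theta$, which is absurd.
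\end{remark}

\begin{thebibliography}{Deb95b}

\bibitem[B\u{a}d04]{Bad04} L.~B\u{a}descu, \emph{Projective geometry and formal geometry}, Birkh\"auser, Basel, 2004.

\bibitem[BS94]{BS94} S.~Bando and Y.-T.~Siu, \emph{Stable sheaves and Einstein--Hermitian metrics}, Geometry and analysis on complex manifolds, World Scientific, 1994, 39--50.

\bibitem[Bar75]{Bar75} W.~Barth, \emph{Submanifolds of low codimension in projective space}, Proceedings of the International Congress of Mathematicians (Vancouver, 1974), Vol.~1, 1975, 409--413.

\bibitem[BV74]{BV74} W.~Barth and A.~Van de Ven, \emph{A decomposability criterion for algebraic $2$-bundles on projective spaces}, Invent. Math. \textbf{25} (1974), 91--106.

\bibitem[BD23]{BD23} O.~Benoist and O.~Debarre, \emph{Smooth subvarieties of Jacobians}, \'Epijournal G\'eom. Alg\'ebrique, special volume in honour of C.~Voisin (2023).

\bibitem[BEL91]{BEL91} A.~Bertram, L.~Ein, and R.~Lazarsfeld, \emph{Vanishing theorems, a theorem of Severi, and the equations defining projective varieties}, J. Amer. Math. Soc. \textbf{4} (1991), 587--602.

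\bibitem[BL04]{BL04} C.~Birkenhake and H.~Lange, \emph{Complex abelian varieties}, second edition, Springer, 2004.

\bibitem[Deb95a]{Deb95a} O.~Debarre, \emph{Th\'eor\`emes de connexit\'e et vari\'et\'es ab\'eliennes}, Amer. J. Math. \textbf{117} (1995), 787--805.

\bibitem[Deb95b]{Deb95b} O.~Debarre, \emph{Fulton--Hansen and Barth--Lefschetz theorems for subvarieties of abelian varieties}, J. Reine Angew. Math. \textbf{467} (1995), 187--197.

\bibitem[DPS94]{DPS94} J.-P.~Demailly, T.~Peternell, and M.~Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. \textbf{3} (1994), 295--345.

\bibitem[Fal81]{Fal81} G.~Faltings, \emph{Ein Kriterium f\"ur vollst\"andige Durchschnitte}, Invent. Math. \textbf{62} (1981), 393--401.

\bibitem[FL83]{FL83} W.~Fulton and R.~Lazarsfeld, \emph{Positive polynomials for ample vector bundles}, Ann. of Math. \textbf{118} (1983), 35--60.

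\bibitem[Har68]{Har68} R.~Hartshorne, \emph{Cohomological dimension of algebraic varieties}, Ann. of Math. \textbf{88} (1968), 403--450.

\bibitem[Har71]{Har71} R.~Hartshorne, \emph{Ample vector bundles on curves}, Nagoya Math. J. \textbf{43} (1971), 73--89.

\bibitem[Har74]{Har74} R.~Hartshorne, \emph{Varieties of small codimension in projective space}, Bull. Amer. Math. Soc. \textbf{80} (1974), 1017--1032.

\bibitem[HM68]{HM68} H.~Hironaka and H.~Matsumura, \emph{Formal functions and formal embeddings}, J. Math. Soc. Japan \textbf{20} (1968), 52--82.

\bibitem[HS85]{HS85} A.~Holme and M.~Schneider, \emph{A computer aided approach to codimension $2$ subvarieties of $\bP_n$, $n\geq 6$}, J. Reine Angew. Math. \textbf{357} (1985), 205--220.

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[Pre26]{Pre26} \emph{On projective varieties of degree less than their dimension}, preprint (2026), arXiv:2612.15357.

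\bibitem[Ran83]{Ran83} Z.~Ran, \emph{On projective varieties of codimension $2$}, Invent. Math. \textbf{73} (1983), 333--336.

\bibitem[Sch55]{Sch55} I.~J.~Schoenberg, \emph{On the zeros of the generating functions of multiply positive sequences and functions}, Ann. of Math. \textbf{62} (1955), 447--471.

\bibitem[Som82]{Som82} A.~J.~Sommese, \emph{Complex subspaces of homogeneous complex manifolds. II. Homotopy results}, Nagoya Math. J. \textbf{86} (1982), 101--129.

\bibitem[UY86]{UY86} K.~Uhlenbeck and S.-T.~Yau, \emph{On the existence of Hermitian--Yang--Mills connections in stable vector bundles}, Comm. Pure Appl. Math. \textbf{39} (1986), S257--S293.

\end{thebibliography}

\end{document}
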